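\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{tm}{Theorem}[subsection]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}
\newtheorem{defi}[tm]{Definition}
\newtheorem{ass}[tm]{Assumption}

\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\F{\mathbb F}
\newcommand\A{\mathbb A}
\newcommand\PP{\mathbb P}
\newcommand\Gm{\mathbb G_m}
\newcommand\cO{\mathcal O}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cL{\mathcal L}
\newcommand\cN{\mathcal N}
\newcommand\pH{{}^p\!H}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\End{\mathrm{End}}
\newcommand\Fr{\mathrm{Fr}}
\newcommand\ov{\overline}
\newcommand\fin{\hspace*{\fill}$\square$\medskip}

\title{Integral aspects of the Decomposition Theorem}
\author{Claude}
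\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a morphism of projective varieties over $\F_q$ whose graph has degree $d$ in $\PP^N\times\PP^N$, we construct an integer $\Delta\le q^{d^{C(N)}}$ with the following property. For every prime $\ell$ not dividing $\Delta$, the Decomposition Theorem, semisimplicity included, and the Relative Hard Lefschetz Theorem hold with $\Z_\ell$- and $\F_\ell$-coefficients. The varieties may be singular, and the exponential dependence on $d$ cannot be avoided. The proof rests on a bound for the primes at which a pure perverse sheaf has non-trivial decomposition numbers. We deduce corollaries on the denominators of the projectors of the Decomposition Theorem, on the intersection pairing, and on the number of exceptional primes.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $f:X\to Y$ be a map of projective varieties and $\eta$ an $f$-ample class. With coefficients of characteristic zero, $f_*IC_X$ is a sum of shifted simple perverse sheaves \cite{bbd}, and $\eta$ singles out an isomorphism $g_\eta$ realizing the splitting \cite{de94}. With coefficients in $\F_\ell$ the theorem can fail. Deciding for which $\ell$ it fails is a basic problem of modular representation theory \cite{jmw}. In the setting of Lusztig's conjecture, Fiebig \cite{fie} has bounded the exceptional primes, and Williamson \cite{wil} has shown that they grow at least exponentially.

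The same primes appear in the theory of algebraic cycles. De Cataldo and Migliorini \cite{dcm} proved that the projectors attached to $g_\eta$ are Hodge classes, and asked whether they are algebraic. They later showed that they are motivated \cite{dcm2}. If the projectors are given by algebraic cycles, then they are $\ell$-integral for every $\ell$ prime to the denominators of these cycles. One may try to produce such a denominator, and to estimate it, without having the cycles.

Over $\mathbb C$ there are finitely many exceptional primes, simply because the decomposition exists over $\Q$. In positive characteristic there is no rational structure, and finiteness is already a deep fact. Gabber \cite{gab} proved that the $\Z_\ell$-cohomology of a smooth projective variety is torsion-free for almost all $\ell$, and Orgogozo \cite{org} made this uniform in families. Cadoret, Hui and Tamagawa \cite{cht} proved that the geometric monodromy of a smooth proper family is semisimple modulo $\ell$ for almost all $\ell$. Cadoret \cite{cad} has developed a theory of weights on curves with ultraproduct coefficients. We understand that a higher-dimensional version has been announced by Cadoret and Zheng, and we make no claim to the qualitative statement for almost all $\ell$. These works do not bound the exceptional primes. Explicit torsion bounds are given in \cite{kv} for smooth varieties which lift to characteristic zero.

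In this paper we prove a bound for an arbitrary projective map over a finite field $\F_q$. If the graph of $f$ has degree $d$ in $\PP^N\times\PP^N$, then Theorem \ref{main} gives a single positive integer
$$\Delta\;\le\;q^{\,d^{\,C}},\qquad C=C(N),$$
away from which the decomposition, the Relative Hard Lefschetz Theorem and semisimplicity all hold integrally and modulo $\ell$. Proposition \ref{sharp} shows that exceptional primes of size $\exp(\mathrm{const}\cdot d^{1/6})$ occur already for smooth surfaces. We do not prove that the projectors are algebraic, and we do not optimize $C$.

The paper is organized as follows. The key result is Theorem \ref{reg}: away from an integer of controlled size, the simple constituents of a pure perverse sheaf remain simple and distinct modulo $\ell$. It is proved by means of an exact and faithful functor from perverse sheaves to local systems (\S\ref{trans}), which reduces it to a statement on the line. That statement (\S\S\ref{wts}--\ref{curves}) adapts two ideas to finite coefficients. One is Deligne's use of tensor powers \cite[1.8]{weil2}. The other is Laumon's realization of a cohomology group as a stalk of an integral transform \cite{lau87}; see also \cite{cad}. The third tensor power suffices, and this is what makes the argument effective. In \S\ref{hyp} we return to the map $f$ through the hyperplane section argument of \cite[5.4]{bbd}. The sizes of all sheaves are controlled by the complexity theory of \cite{qst}. The consequences are drawn in \S\ref{appl}.

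\subsection{Notation and preliminaries}
\label{nota}

The following notation is used throughout.

-- $k$: an algebraic closure of $\F_q$, of characteristic $p$. An index $0$ marks an object over $\F_q$, and dropping it means passing to $k$. Tate twists are omitted over $k$.

-- $\Fr$: the geometric Frobenius. A {\em Weil integer} is a Weil number which is an algebraic integer.

-- $E,\cO,\varpi,\Lambda$: a finite extension of $\Q_\ell$, $\ell\ne p$, its ring of integers, a uniformizer and the residue field. We enlarge $E$ freely, and ``simple'' means absolutely simple.

-- $M_E=M\otimes E$ and $\ov M=M\otimes^L\Lambda$, for a complex $M$ of $\cO$-sheaves. All functors are derived, and $\pH^i$ is cohomology for the middle perversity.

-- $\cL_\chi$, $\cL_\psi$: Kummer sheaves, extended by zero, and Artin--Schreier sheaves.

-- $C$: a constant which may change from line to line. It depends only on the dimensions of the ambient spaces and on a bound $W$ for the weights, and never on $p$, $q$ or $\ell$. The size parameters $b,c,d$ are integers $\ge2$.

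\medskip
We use the theory of weights of \cite{weil2} and \cite[Ch.~5]{bbd}, and in particular the following facts.

(W1) If the Frobenius eigenvalues of a sheaf are Weil integers of weight $\le v$, then those on its $H^i_c$ are Weil integers of weight $\le v+i$ (\cite[3.3.1]{weil2}, \cite[XXI, 5.2.2]{sga7}).

(W2) A lisse sheaf on a smooth variety which is pure on a dense open set is pure, and it is geometrically semisimple (\cite[1.8.10, 3.4.1]{weil2}). The perverse cohomology sheaves of a pure complex are pure and geometrically semisimple.

(W3) (Gabber \cite{fuj}) Suppose that pure perverse sheaves on an open set, for various $\ell$, have the same trace function, with values in a number field. Then the same holds for their intermediate extensions.

(W4) The Fourier transform, with coefficients in $E$ or in $\Lambda$, is an equivalence which preserves perversity. Over $E$ it preserves purity. For $\chi$ non-trivial it exchanges $\cL_{\chi^{-1}}[1]$ and $\cL_\chi[1]$, up to a Gauss sum (\cite{kl}, \cite{lau87}).

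\medskip
For perverse sheaves over $\cO$ see \cite{jut}. A {\em lattice} in a perverse $E$-sheaf $P$ is a torsion-free perverse $\cO$-sheaf $M$ with $M_E=P$. Its reduction $\ov M$ is perverse, and the Jordan--H\"older factors of $\ov M$ depend only on $P$. Let $\lambda(P)$ be their number. For every complex $M$ of $\cO$-sheaves there are exact sequences
$$0\to \pH^i(M)/\varpi\to \pH^i(\ov M)\to \pH^{i+1}(M)[\varpi]\to0 .$$
Hence
\begin{equation}
\label{uc}
\mathrm{length}\;\pH^i(\ov M)\;\ge\;\lambda(\pH^i(M_E)),
\end{equation}
with equality if and only if $\pH^i(M)$ and $\pH^{i+1}(M)$ are torsion-free.

\begin{defi}
{\rm A perverse $E$-sheaf on a variety over $k$ is {\em regular} if it is semisimple and its distinct simple constituents have simple, pairwise non-isomorphic reductions. We use the same word for lisse sheaves on smooth varieties.}
\end{defi}

Regularity can be checked on a Zariski open cover. Indeed, a simple perverse sheaf restricts to a simple one on every open set meeting its support, and is determined by that restriction.

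\begin{lm}
\label{latt}
Let $P=\bigoplus P_i^{\,m_i}$ be regular, with the $P_i$ simple and distinct, and let $M_i$ be a lattice in $P_i$. Then every lattice $M$ in $P$ is isomorphic to $\bigoplus M_i^{\,m_i}$. In particular $\ov M$ is semisimple.
\end{lm}
{\em Proof.} The module $\Hom(M_i,M)$ is free of rank $m_i$, and its reduction injects into $\Hom(\ov M_i,\ov M)$. The $\ov M_i$ are simple and distinct. Therefore the evaluation map $\bigoplus M_i\otimes\Hom(M_i,M)\to M$ is injective modulo $\varpi$. The two reductions have the same length, so the map is an isomorphism modulo $\varpi$. We conclude by Nakayama's Lemma.
\fin

\subsection{Review of \cite{qst}}

The {\em complexity} $c(K)$ of a complex of $E$-sheaves on $\PP^s$ is the maximum, over $0\le m\le s$, of the total Betti number of its restriction to a geometric generic linear subspace of dimension $m$. A complex on a subvariety is first extended by zero. We need the following results of Sawin, Forey, Fres\'an and Kowalski.

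(Q1) Tensor product, duality, and direct and inverse images under a fixed morphism produce complexes whose complexity is at most a constant times the product of the complexities of the inputs. The constant depends only on the embedding dimensions and on the number and degrees of the defining equations (\cite[6.8, 6.21]{qst}).

(Q2) Complexity is subadditive in triangles. The sum of the complexities of the Jordan--H\"older factors of all the $\pH^i(K)$ is at most $C\,c(K)$ (\cite[6.15]{qst}).

(Q3) The cohomology sheaves of a complex $K$ on $\A^s$ are lisse outside a hypersurface of degree at most $C\,c(K)$ (\cite[6.23]{qst}).

(Q4) The constant sheaf on a subvariety of degree $d$, or on its complement, has complexity at most $d^C$. The sheaves $\cL_\chi$ and $\cL_\psi$ on $\A^1$ have absolutely bounded complexity (\cite[6.21 and \S7]{qst}).

\section{Reduction modulo $\ell$}

\subsection{Weights modulo $\ell$ on the line}
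\label{wts}

In this subsection and the next we work under the following hypothesis.

\begin{ass}
\label{asscurve}
$U_0\subseteq\A^1_0$ is a dense open set and $F$ is a number field of degree $\le b$, embedded in $E$. The sheaf $\cF_0\neq0$ is a lisse sheaf of free $\cO$-modules on $U_0$. Its Frobenius polynomials have coefficients in $F$, and their roots are Weil integers of weight exactly $v\le W$. Finally, $c(\cF_E)\le b$.
\end{ass}

The rank of $\cF$ is at most $b$. By the Euler characteristic formula, $\PP^1\setminus U$ has at most $b+2$ points. We replace $q$ by $q^{2b}$ and $F$ by $F(\sqrt{-3})$. We can then fix a point $x_0\ne0$ in $U_0(\F_q)$ and an $F$-valued character $\chi$ of $\F_q^*$, of order $2$ if $p$ is odd and of order $3$ if $p=2$. These choices do not involve $\ell$.

Put $\cE_0=\cF_0\otimes\cF_0^\vee(-v)$. Its eigenvalues are Weil integers of weight $2v$. Let $\Sigma$ be the multiset of its eigenvalues at $x_0$. Note that $q^v\in\Sigma$.

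By (W1), no number $q\beta$ with $\beta\in\Sigma$ is an eigenvalue on $H^1_c(U,\cE_E)$. We need the same fact modulo $\ell$, for subquotients which may not lift to characteristic zero.

\begin{pr}
\label{weil}
There is a positive integer $\delta\le q^{b^C}$ which depends only on $b$, $U_0$ and the Frobenius polynomials of $\cF_0$, with the following property. Suppose that $\ell\nmid\delta$, and let $\cN_0$ be a lisse subquotient of $\ov\cE_0$. Then no eigenvalue of $\Fr$ on $H^1_c(U,\cN)$ is the reduction of a number $q\beta$ with $\beta\in\Sigma$.
\end{pr}
{\em Proof.} The integer $\delta$ will be a multiple of $6$, so we assume $\ell\ge5$. For a lisse sheaf $\cN_0$ on $U_0$, define a complex on the $t$-line by
$$\Psi(\cN)=pr_{2!}\big(pr_1^*\cN\otimes\cL_\chi(1-tx)\big),\qquad (x,t)\in U\times\A^1 .$$
Its stalk at $t=0$ is $R\Gamma_c(U,\cN)$.

Let $U'=\{t\ne0:1/t\in U\}$. For $t\in U'$, the inertia group at $x=1/t$ acts by a non-trivial character, so the stalk of $\Psi(\cN)$ at $t$ is concentrated in degree $1$. As $t$ varies in $U'$, the singular points stay distinct and their Swan conductors are constant. So $\Psi(\cN)$ is lisse on $U'$ by \cite{lau81}. Thus $\cN\mapsto\cH^1\Psi(\cN)|_{U'}$ is an exact functor to lisse sheaves, and it commutes with reduction.

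Put $\cG=\cH^1\Psi(\cE)|_{U'}$, $\cB=\cG^{\otimes3}$ and $t_0=1/x_0$. By (W1), the eigenvalues of $\cB_E$ are Weil integers of weight $\le 6v+3$. Consider
$$Q(z)=\frac{\det(z-\Fr\,|\,H^1_c(U',\cB_E))}{\det(z-\Fr\,|\,H^2_c(U',\cB_E))}\,\det(z-q\,\Fr\,|\,\cB_{t_0})^2,\qquad R(z)=\prod_{\beta\in\Sigma}\big(z-(q\beta)^3\big).$$
Since $H^2_c(U',\cB)$ is a quotient of $\cB_{t_0}(-1)$, the function $Q$ is a polynomial. It vanishes at the eigenvalues on $H^1_c(U',\cB_E)$ and at those on $\cB_{t_0}(-1)$. By the trace formula, $Q$ and $R$ lie in $F[z]$ and are determined by the Frobenius polynomials of $\cF_0$. By (Q1) and (Q4), their degrees are at most $b^C$.

The roots of $Q$ are Weil integers of weight $\le6v+5$, while those of $R$ have weight $6v+6$. Hence
$$\delta:=6\,\big|N_{F/\Q}\,\mathrm{Res}(Q,R)\big|\;\le\;6\,(2q^{3v+3})^{[F:\Q]\deg Q\deg R}$$
is a positive integer of the required size.

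Let $\gamma$ be an eigenvalue on $H^1_c(U,\cN)$. It suffices to show that $\gamma^3$ is a root of $Q$ modulo $\varpi$.

Put $\cA=\cH^1\Psi(\cN)$. The map $pr_2$ is affine, so $\Psi(\cN)[2]$ lies in perverse degrees $\ge0$ by Artin's theorem. Since $\cH^0\Psi(\cN)=0$, this implies that $\cA$ has no sections with finite support. That is, the stalk of $\cA$ at $0$ injects into its generic stalk. The same then holds for $\cA^{\otimes3}$, so that $H^0_c(U'\cup\{0\},\cA^{\otimes3})=0$. We obtain a Frobenius-equivariant injection
$$H^1_c(U,\cN)^{\otimes3}\hookrightarrow H^1_c(U',\cA^{\otimes3}).$$

On $U'_0$, the sheaf $\cA^{\otimes3}$ is one of the graded pieces $\cB_j$ of a filtration of $\ov\cB$ by lisse subsheaves. In the Grothendieck group of $\Lambda[\Fr]$-modules, the class $\sum_j\big([H^1_c(U',\cB_j)]-[H^2_c(U',\cB_j)]\big)$ is the reduction of $[H^1_c(U',\cB_E)]-[H^2_c(U',\cB_E)]$. So either $\gamma^3$ is the reduction of an eigenvalue on $H^1_c(U',\cB_E)$, or it occurs in some $H^2_c(U',\cB_j)$. The latter is a subquotient of $\ov\cB_{t_0}(-1)$. In both cases $\gamma^3$ is a root of $Q$ modulo $\varpi$.
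\fin

\subsection{Regularity on the line}
\label{curves}

\begin{pr}
\label{curve}
Under Assumption \ref{asscurve}, if $\ell\nmid\delta$, then $\cF_E$ is regular on $U$.
\end{pr}
{\em Proof.} We first show that $\ov\cF$ is semisimple on $U$. Its socle $\cF'$ is defined over $\F_q$. Let $\cF''$ be the quotient. The class of the extension in $H^1(U,\cF'\otimes\cF''^\vee)$ is fixed by $\Fr$. If it were non-zero, then by Poincar\'e duality $q\cdot q^v$ would be an eigenvalue on $H^1_c(U,\cN)$, where $\cN=\cF''\otimes\cF'^\vee(-v)$. This contradicts Proposition \ref{weil}. So the socle is a direct summand, and $\cF''=0$.

Next, $H^2_c(U,\cE)[\varpi]$ is a quotient of $H^1_c(U,\ov\cE)$. It is also a subquotient of $\cE_{x_0}(-1)$, so its eigenvalues are reductions of numbers $q\beta$. By Proposition \ref{weil} it vanishes. Hence $H^2_c(U,\ov\cE)$ and $H^2_c(U,\cE_E)$ have the same dimension. By duality,
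$$\dim\End(\ov\cF)=\dim\End(\cF_E).$$
Write $\cF_E=\bigoplus\cF_i^{\,m_i}$ with the $\cF_i$ simple and distinct. Let $d_{ij}$ be the multiplicity of the $j$-th simple $\Lambda$-sheaf in the reduction of $\cF_i$. Since $\ov\cF$ is semisimple, the last equality reads
$$\sum_{i,i'}m_im_{i'}\sum_jd_{ij}d_{i'j}=\sum_im_i^2 .$$
So $\sum_jd_{ij}d_{i'j}$ equals $1$ for $i=i'$ and $0$ otherwise. This is regularity.
\fin

\subsection{The transform $\Phi_\chi$}
\label{trans}

The reduction of a simple perverse sheaf may have constituents with smaller support, and restriction to an open set does not see them. We now define a functor which sees all the constituents at the generic point.

Let $e=2$ if $p$ is odd and $e=3$ if $p=2$. Let $V\simeq\A^{2s}$ be the space of polynomials $g(x)=\sum_{i=1}^s(a_ix_i^e+a'_ix_i)$ on $\A^s$. Let $\chi$ be a non-trivial character of order prime to $\ell$. For a complex $A$ on $\A^s$ put
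$$\Phi_\chi(A)=pr_!\big(A\otimes\cL_\chi(g(x)+t)\big)\ \text{ on }V\times\A^1,\qquad
G(A)=pr_!\big(A\otimes\cL_\psi(g(x))\big)[2s]\ \text{ on }V,$$
where $pr$ forgets $x$. The functor $G$ is the direct image under the closed embedding $x\mapsto(x_i^e,x_i)_i$, followed by the Fourier transform. So it is exact and fully faithful on perverse sheaves, and it preserves simple objects. We use $G$ only as a tool: its traces lie in $\Q(\zeta_p)$, whose degree is too large for our estimates.

\begin{lm}
\label{full}
If $A\ne0$ has coefficients in $E$ or in $\Lambda$, then the generic stalk of $G(A)$ is non-zero.
\end{lm}
{\em Proof.} We argue over an arbitrary algebraically closed field of characteristic $p$.

Let $s=1$, and suppose that the generic stalk is zero. Then, for almost all $a$, the Fourier transform of $A\otimes\cL_\psi(ax^e)$ has finite support. So this complex is a sum of shifts of sheaves $\cL_\psi(a'x)$. Comparing two values of $a$, we find $a\neq0$ and $a'$ with $\cL_\psi(ax^e)\simeq\cL_\psi(a'x)$. This is absurd, because the Swan conductors differ.

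For $s>1$, choose a point $y\in\A^{s-1}$ such that $A$ is non-zero on $\A^1\times\{y\}$. Twist by $\cL_\psi(a_1x_1^e+a_1'x_1)$, with $(a_1,a_1')$ a geometric generic point, and apply $pr_!$ in the variable $x_1$. By the case $s=1$, the resulting complex on $\A^{s-1}$ is non-zero at $y$. We conclude by induction.
\fin

Let $\mu:V\times\Gm\to V$ be the map $(g,z)\mapsto zg$, and let $j:V\times\Gm\to V\times\A^1$ be the inclusion. Put
$$G_\chi(A)=\mu^*G(A)[1]\otimes\cL_{\chi^{-1}}(z).$$
By (W4) and the projection formula we have, up to a Gauss sum,
\begin{equation}
\label{ft}
\Phi_\chi(A)[2s+1]\;\simeq\;\mathrm{FT}_z\big(j_!\,G_\chi(A)\big),
\end{equation}
where $\mathrm{FT}_z$ is the Fourier transform in the last variable.

We call $\chi$ {\em generic} for a perverse $E$-sheaf $P$ if the generic stalk of $G_\chi(P)$ has no invariants under the inertia group of the divisor $z=0$. The number of characters which are not generic is at most the generic rank of $G(P)$.

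\begin{pr}
\label{phi}
Let $T(A)$ be the generic stalk of $\Phi_\chi(A)$, with the action of the Galois group of $k(V\times\A^1)$.

$(i)$ On perverse sheaves with coefficients in $E$ or $\Lambda$, the functor $T$ is concentrated in degree $0$, exact and faithful. It sends lattices to lattices and commutes with reduction.

$(ii)$ Let $P_0$ be perverse and pure of weight $w$, and let $\chi$ be generic for $P$. Then, on a dense open set, $\Phi_\chi(P_0)$ is a lisse sheaf pure of weight $w$. Moreover, $T$ sends the distinct simple constituents of $P$ to distinct simple representations.

$(iii)$ In the situation of $(ii)$, if $T(P)$ is regular, then $P$ is regular.
\end{pr}
{\em Proof.} $(i)$ The map $j$ is affine, so the right-hand side of (\ref{ft}) is an exact functor to perverse sheaves. Suppose that $T(A)=0$. Over the geometric generic point of $V$, the Fourier transform of $j_!G_\chi(A)$ then has finite support. So $j_!G_\chi(A)$ is lisse on that line. It vanishes at $z=0$, hence also at $z=1$. By Lemma \ref{full}, $A=0$.

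The functor $\Phi_\chi$ commutes with reduction. If $M$ is a lattice, then $T(M)$ is a perfect complex whose reduction is concentrated in degree $0$. Hence it is a free module.

$(ii)$ The map $\mu$ is isomorphic to a projection. So, by Lemma \ref{full}, $G_\chi$ sends distinct simple objects to distinct simple objects with full support. Since $\chi$ is generic, $j_!G_\chi(P)=j_{!*}G_\chi(P)$ over a dense open set of $V$. Over that set, both $j_{!*}$ and $\mathrm{FT}_z$ preserve purity and send distinct simple objects to distinct simple objects. By $(i)$ the resulting simple objects have full support, so they are determined by their generic stalks, and these are simple. The weight is read off from (\ref{ft}).

$(iii)$ Let the $M_i$ be lattices in the distinct simple constituents of $P$. By $(i)$ and $(ii)$, the representations $T(\ov M_i)$ are simple and distinct. Since $T$ is exact and faithful, the $\ov M_i$ are simple and distinct.
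\fin

\subsection{Regularity of pure perverse sheaves}

\begin{tm}
\label{reg}
Let $K_0$ be a pure complex of $E$-sheaves on $\A^s_0$ with $c(K)\le c$. Assume that the Frobenius eigenvalues on its stalks are Weil integers of weight $\le W$, and that its trace function has values in $\Z$. There is a positive integer $\Delta\le q^{c^C}$, depending only on $s$, $W$, $c$ and the trace function, such that all the $\pH^i(K)$ are regular if $\ell\nmid\Delta$.
\end{tm}
{\em Proof.} Let $b=c^C$, with $C$ so large that $b$ bounds all the ranks, degrees and complexities met below. This is possible by (Q1)--(Q4), since none of the bounds involves the order of $\chi$.

We begin with choices which do not involve $\ell$. Fix a prime $m\ne p$ with $b+1<m\le4b+4$, and replace $q$ by $q^{m-1}$. Fix a character $\chi$ of $\F_q^*$ of order $m$, with values in $F=\Q(\zeta_m)$. Fix a subset $S\subseteq\F_q$ with $b+1$ elements.

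Assume $\ell\ne m$. The $m-1$ embeddings of $F$ in $E$ turn $\chi$ into more than $b$ distinct characters. We choose an embedding for which $\chi$ is generic for all the $\pH^i(K)$.

Put $r=2s+1$, and let $w$ be the weight of $K_0$. By (Q3), the sheaves $\cH^i=\cH^i\Phi_\chi(K)$ are lisse on the complement $\Omega\subseteq\A^r$ of a hypersurface of degree $\le b$. By Proposition \ref{phi} and (W2), $\cH^i$ has generic stalk $T(\pH^i(K))$ and is pure of weight $w+i$ on $\Omega$. By (W1) its eigenvalues are Weil integers, and $0\le w+i\le W+2s$ if $\cH^i|_\Omega\ne0$.

The trace function of $\Phi_\chi(K_0)$ has values in $F$ and is determined by that of $K_0$. The weights of the $\cH^i$ are distinct. So the Frobenius polynomials of each $\cH^i$ on $\Omega$ have coefficients in $F$, and they are determined by the trace function of $K_0$ and by the weight $w+i$.

We now choose a line. For $(y,y')\in\A^{2r}$ let $L$ be the parametrized line $t\mapsto y+ty'$. Extend $\mathcal{E}nd(\cH^i|_\Omega)$ by zero, pull it back to $\A^{2r}\times\A^1$, and take the direct image with compact supports on $\A^{2r}$. If $y\in\Omega$ and $y'\neq0$, then the stalk in degree $2$ at $(y,y')$ has dimension $\dim\End(\cH^i|_{L\cap\Omega})$.

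By Bertini's theorem \cite[6.3, 6.7]{jou}, every connected finite \'etale cover of $\Omega$ stays connected over the geometric generic line. So the generic value of this dimension is $\dim\End(\cH^i|_\Omega)$. By (Q1)--(Q4), there is a hypersurface of degree $\le b$ in $\A^{2r}$ outside of which $y\in\Omega$, $y'\ne0$, and
\begin{equation}
\label{ends}
\End(\cH^i|_{L\cap\Omega})=\End(\cH^i|_\Omega)\qquad\text{for all }i.
\end{equation}
Such a hypersurface cannot contain $S^{2r}$. We take $(y,y')\in S^{2r}$ outside of it.

The restriction $\cH^i|_{L\cap\Omega}$ is pure, hence semisimple. By (\ref{ends}), the distinct simple constituents of $\cH^i|_\Omega$ stay simple and distinct on $L\cap\Omega$. So if $\cH^i|_{L\cap\Omega}$ is regular, then $\cH^i|_\Omega$ is regular, and then so is $\pH^i(K)$ by Proposition \ref{phi}$(iii)$.

Suppose that $\cH^i|_{L\cap\Omega}\neq0$. Extend it to the largest open set $U_0\subseteq\A^1_0$ on which it is unramified, and choose a lattice $\cF_0$ in the extension. This does not increase the complexity. The eigenvalues at the added points are still integral, because the new stalks inject into $H^1_c(L\cap\Omega,\cH^i)$. By (W3), the Frobenius polynomials of $\cF_0$ have coefficients in $F$. Also by (W3), these polynomials and the set $U_0$ are determined by the polynomials at almost all points. Hence they are determined by the trace function of $K_0$ and by $(y,y',v)$, where $v=w+i$.

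Assumption \ref{asscurve} therefore holds, with $4b+4$ in place of $b$. Let $\delta(y,y',v)$ be the integer of Proposition \ref{weil}. Put
$$\Delta=m\prod\delta(y,y',v).$$
The product is over the triples in $S^{2r}\times\{0,\dots,W+2s\}$ which arise in this way for some $\ell$ and some $K_0$ with the given trace function. There are at most $c^C$ factors, each at most $q^{c^C}$. If $\ell\nmid\Delta$, we conclude by Proposition \ref{curve}.
\fin

\subsection{Hyperplane sections}
\label{hyp}

Here we work over $k$. Let $\pi:\PP\to Z$ be a projective bundle of relative dimension $a$, with hyperplane class $\eta$, and let $M$ be a lattice on $\PP$. We say that $(\pi,M)$ is {\em Lefschetz} if all the $\pH^i(\pi_*M)$ are torsion-free and
$$\eta^i:\pH^{-i}(\pi_*\ov M)\to\pH^i(\pi_*\ov M)$$
is an isomorphism for every $i\ge0$. This is automatic when $a=0$.

Let $a\ge1$. Let $\check\pi:\check\PP\to Z$ be the dual bundle and $H\subseteq\PP\times_Z\check\PP$ the universal hyperplane. The projections $u:H\to\PP$ and $h:H\to\check\PP$ are $\PP^{a-1}$-bundles. Put
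$$M'=u^*M[a-1],\qquad B=\pH^0(h_*M'),\qquad \rho=\check\pi^*[a].$$
The functor $\rho$ is exact and fully faithful on perverse sheaves, and it preserves simple objects \cite[4.2.5, 4.2.6]{bbd}. We say that the objects in its image {\em come from} $Z$.

We recall the following from \cite[5.4.10--5.4.15]{bbd}. For $A=M_E$ or $A=\ov M$, and $A'=u^*A[a-1]$, there are restriction and Gysin maps
\begin{equation}
\label{wl}
\rho\,\pH^{-i}(\pi_*A)\to\pH^{-i+1}(h_*A'),\qquad \pH^{i-1}(h_*A')\to\rho\,\pH^{i}(\pi_*A).
\end{equation}
For $i\ge2$ they are isomorphisms. For $i=1$ the first is injective and the second is surjective. Their composition with $\eta^{i-1}$ in the middle is $\rho(\eta^i)$. These statements use only Artin's theorem on affine maps, so they hold for both kinds of coefficients. Moreover, for $A=M_E$ and $i=1$, the maps (\ref{wl}) exhibit the largest subobject and the largest quotient of $B_E$ which come from $Z$.

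\begin{pr}
\label{step}
If $(h,M')$ is Lefschetz and $B_E$ is regular, then $(\pi,M)$ is Lefschetz.
\end{pr}
{\em Proof.} By hypothesis $B$ is a lattice and $\ov B=\pH^0(h_*\ov{M'})$. By Lemma \ref{latt}, $B=B'\oplus B''$, where $B'_E$ is the sum of the simple constituents which come from $Z$.

We claim that no constituent of $\ov{B''}$ comes from $Z$. Let $I$ be a lattice in a simple constituent of $B_E$, and suppose that $\ov I$ comes from $Z$. Then $\ov I$ has support $\check\pi^{-1}(Z')$ for some closed $Z'\subseteq Z$. It is a shifted lisse sheaf on $\check\pi^{-1}(Z'')$, for some smooth dense open set $Z''\subseteq Z'$. By d\'evissage, the same holds for $I$. Projective spaces are simply connected, so this lisse sheaf descends to $Z''$. Hence $I_E$, which is its intermediate extension, comes from $Z$. This proves the claim.

It follows that $\rho\,\pH^{-1}(\pi_*\ov M)$ injects into $\ov{B'}$, and that $\ov{B'}$ surjects onto $\rho\,\pH^{1}(\pi_*\ov M)$. On the other hand,
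$$\mathrm{length}\;\ov{B'}=\lambda(B'_E)=\lambda(\pH^{\pm1}(\pi_*M_E)).$$
By (\ref{uc}), both maps are isomorphisms, and equality holds in (\ref{uc}) for $\pi_*M$ in degrees $\pm1$. In particular $\eta$ is an isomorphism from degree $-1$ to degree $1$.

For $i\ge2$, we use (\ref{wl}) and the hypothesis on $(h,M')$. They show that $\eta^i$ is an isomorphism, and that equality holds in (\ref{uc}) in degrees $\pm i$. Thus equality holds in every non-zero degree, and this forces all the $\pH^i(\pi_*M)$ to be torsion-free.
\fin

\subsection{The isomorphism $g_\eta$ is integral}

Let $X_0\subseteq\PP^N\times\PP^N$ be a closed subvariety over $\F_q$, of pure dimension $n$ and of degree at most $d$ in the Segre embedding. Let $f:X\to Y=\PP^N$ be the second projection, and let $\eta$ be the hyperplane class of the first factor. Every map of projective varieties over $\F_q$ takes this form, up to a closed embedding of the target. For a coefficient ring $R$, let $IC_X(R)$ be the intermediate extension of $R[n]$ from the smooth locus of $X$.

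\begin{tm}
\label{main}
There is a positive integer $\Delta\le q^{d^{C}}$, with $C$ depending only on $N$, such that the following statements hold over $k$ for every prime $\ell\nmid\Delta$.

$(i)$ $IC_X(\Z_\ell)\otimes^L\F_\ell\simeq IC_X(\F_\ell)$.

$(ii)$ The perverse sheaves $\pH^i(f_*IC_X(\Z_\ell))$ are torsion-free. After a finite extension of scalars, each is a direct sum of lattices in simple perverse sheaves. The distinct summands have simple and distinct reductions. In particular $\pH^i(f_*IC_X(\F_\ell))$ is semisimple, with the same supports and multiplicities as in characteristic zero.

$(iii)$ For $R=\Z_\ell$ or $\F_\ell$, and every $i\ge0$,
$$\eta^i:\ \pH^{-i}(f_*IC_X(R))\;\simeq\;\pH^{i}(f_*IC_X(R)).$$

$(iv)$ For $R=\Z_\ell$ or $\F_\ell$, Deligne's isomorphism is defined over $R$:
$$g_\eta:\ \bigoplus_i\pH^i(f_*IC_X(R))[-i]\;\simeq\;f_*IC_X(R).$$
\end{tm}
{\em Proof.} Regard $M=IC_X(\cO)$ as a lattice on $\PP^N\times Y$. By (W3), the trace function of $M_E$ is rational and independent of $\ell$. The eigenvalues on its stalks have weight $\le n$. They are integral by (W1), because $M_E$ is a direct summand of the direct image of the shifted constant sheaf under a projective alteration. The simple summands of $M_E$ are constituents of $\pH^n(E_X)$. Hence $c(M_E)\le d^C$, by (Q2) and (Q4).

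For $0\le j\le N$, let $Z_j$ be the product of $Y$ with the variety of flags $\PP^N=H_0\supset H_1\supset\dots\supset H_j$, where $H_i$ is linear of codimension $i$. Let $\pi_j:\PP_j\to Z_j$ be the bundle with fibre $H_j$. The map $\PP_j\to\PP^N\times Y$ is smooth. Let $M_{(j)}$ be the pull-back of $M$, shifted so as to be perverse. Then $\pi_{0*}M_{(0)}=f_*M$, and $(\pi_{j+1},M_{(j+1)})$ is the pair $(h,M')$ attached to $(\pi_j,M_{(j)})$ in \S\ref{hyp}.

The complexes $K_{(j)}=\pi_{j*}M_{(j),E}$ are defined over $\F_q$ and pure. Their trace functions are $\Z$-valued and independent of $\ell$. Their eigenvalues are Weil integers of weight $\le4N$, and their complexities are at most $d^C$. Cover $\PP^N\times Y$ and the $Z_j$ by their standard open affine spaces. Apply Theorem \ref{reg} to $M_E$ and to the $K_{(j)}$ on each chart, and let $\Delta$ be $p$ times the product of the resulting integers. Then $\Delta\le q^{d^C}$. For $\ell\nmid\Delta$, the perverse sheaves $M_E$ and $\pH^i(K_{(j)})$ are all regular.

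By Lemma \ref{latt}, $\ov M$ is a sum of simple objects whose supports are the components of $X$. This gives $(i)$.

The pair $(\pi_N,M_{(N)})$ is Lefschetz, since $\pi_N$ is an isomorphism. By Proposition \ref{step} and descending induction, $(\pi_0,M_{(0)})$ is Lefschetz. Together with Lemma \ref{latt}, this gives $(ii)$, and $(iii)$ modulo $\varpi$. Nakayama's Lemma gives $(iii)$ over $\cO$. The statements descend to $\Z_\ell$ and $\F_\ell$.

Finally, the construction of $g_\eta$ works in any triangulated category with a $t$-structure, as soon as $(iii)$ holds (\cite{de94}, \cite[\S2]{dcm}). This gives $(iv)$. The isomorphism is uniquely characterized in terms of $\eta$ and of the truncations. So it is compatible with the passage from $\Z_\ell$ to $\Q_\ell$.
\fin

\subsection{An example: contracting a chain of rational curves}

\begin{pr}
\label{sharp}
Let $p\ne\ell$ be primes. There is a smooth surface $X_0\subseteq\PP^5\times\PP^5$ over $\F_q$ such that $f_*\F_\ell[2]$ is perverse but not semisimple. It has degree at most $d$, where $d=O((\log\ell)^6)$ and $q\le p\,d^2$.
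\end{pr}
{\em Proof.} By \cite{yk}, the sum of the partial quotients of $\ell/a$ is $O((\log\ell)^2)$ on average over $0<a<\ell$. So for some $a$ the Hirzebruch--Jung expansion $\ell/a=[b_1,\dots,b_m]$ has $\sum b_i=O((\log\ell)^2)$. Form a tree from a chain of $m$ vertices by attaching leaves until the $i$-th vertex has valence $b_i$. It has $r=O((\log\ell)^2)$ edges.

Blow up $\PP^1\times\PP^1$ successively at $r$ smooth points of one fibre, so that this fibre becomes a reduced curve with our tree as its dual graph. Call the surface $X$. Each component has self-intersection equal to minus its valence. So the intersection matrix of the chain has determinant $\pm\ell$.

For each component $D$ of the fibre, contracting all the others gives a Hirzebruch surface of invariant $e_D\le r$. Let $L_D$ be the pull-back of its very ample class of degree $1$ on the fibres and of square $e_D+2$. The product of these contractions is a closed embedding, so $L'=\sum_DL_D$ is very ample. The number $-(L_D-L_{D'})^2$ is the distance from $D$ to $D'$ in the tree. Hence $L'^2=O(r^3)$.

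Let $L''$ be the sum of the $L_D$ over the leaves. It is base point free, and it contracts exactly the chain. Put $d=(L'+L'')^2=O(r^3)$, and let $q$ be the least power of $p$ exceeding $d^2$. All the points blown up can be taken rational.

The secant variety of a surface of degree $\le d$ lies in a hypersurface of degree $\le d^2$, unless it fills the space. So we can project from rational points until $L'$ embeds $X$ in $\PP^5$. In the same way, $L''$ gives a map $f:X\to\PP^2\subseteq\PP^5$ which contracts the chain to a point $y$ and contracts no other curve.

The complex $P=f_*\F_\ell[2]$ is perverse. If it were semisimple, the map $H^0(i_y^!P)\to H^0(i_y^*P)$ would be an isomorphism. But this map is the intersection matrix of the chain (cf. \cite{jmw}), which is singular modulo $\ell$.
\fin

\section{Applications}
\label{appl}

We keep the notation of Theorem \ref{main}. We multiply $\Delta$ by the integer which the theorem attaches to the constant map on $X$. The bound keeps the same form.

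\subsection{The intersection pairing on $I\!H(X,\Z_\ell)$}

\begin{tm}
\label{pair}
For $\ell\nmid\Delta$, the groups $I\!H^i(X,\Z_\ell)$ are torsion-free, their reductions are the groups $I\!H^i(X,\F_\ell)$, and the intersection pairing is unimodular.
\end{tm}
{\em Proof.} The first two assertions are Theorem \ref{main}$(i)$ and $(ii)$ for the constant map. The Verdier dual of $IC_X(\Z_\ell)$ is another lattice in $IC_X(\Q_\ell)$, and it agrees with $IC_X(\Z_\ell)$ on the smooth locus. By Lemma \ref{latt} the two lattices coincide. The last assertion follows by duality.
\fin

\subsection{Denominators of the projectors}

The isomorphism $g_\eta$ and the decomposition by supports split $I\!H(X,\Q_\ell)$ into summands $H$, indexed by a perverse degree and a support. Let $p_H$ be the corresponding projectors, as in \cite[\S3.3]{dcm}.

\begin{tm}
For $\ell\nmid\Delta$, every $p_H$ preserves the lattice $I\!H(X,\Z_\ell)$. It therefore defines a class in $I\!H(X,\Z_\ell)\otimes I\!H(X,\Z_\ell)$.
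\end{tm}
{\em Proof.} By Theorem \ref{main}$(ii)$, the projectors onto the supports preserve $\pH^i(f_*IC_X(\Z_\ell))$. By $(iv)$, $p_H$ is then induced by an endomorphism of $f_*IC_X(\Z_\ell)$. The second assertion follows from Theorem \ref{pair}.
\fin

\subsection{The number of exceptional primes}

By Proposition \ref{sharp}, an exceptional prime can be exponentially large. There are nevertheless only polynomially many of them.

\begin{cor}
The conclusions of Theorem \ref{main} fail for at most $d^C\log q$ primes. They hold for some prime $\ell\le d^C\log q$.
\end{cor}
{\em Proof.} The integer $\Delta$ has at most $\log_2\Delta$ prime factors. By Chebyshev's estimate, the product of the primes up to a suitable constant times $\log\Delta$ exceeds $\Delta$.
\fin

\end{document}
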